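# A spectral proof of the polynomial inverse theorem for three-wise correlations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that bounded functions $f,g,h$ have correlation $\varepsilon$ under a power of a pairwise-connected distribution. Bhangale, Khot, Liu and Minzer showed that $f$ then correlates with a product function times a function of bounded degree. Their correlation is doubly exponentially small, and they asked whether it can be made polynomial in $\varepsilon$. We prove that it can, with degree $O(\log(1/\varepsilon))$, and we also obtain the polynomial form of their local theorem. For the swap norm, our exponent is arbitrarily close to optimal and our bounds do not depend on the alphabet. The proofs analyse the self-adjoint matrix obtained by denoising the diagonals of $f\otimes\overline f$.

## 1. Introduction

If $f,g,h$ are 1-bounded functions on a finite abelian group and $|\mathbb E f(x)g(y)h(x+y)|\ge\varepsilon$, then $f$ has a Fourier coefficient of modulus at least $\varepsilon$. Many problems in combinatorics and complexity theory lead to averages of this kind in which no group is given. One has a distribution $\mu$ on a product $\Sigma\times\Gamma\times\Phi$ of finite sets, and one wants to describe the 1-bounded functions satisfying
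$$\big|\mathbb E_{(x,y,z)\sim\mu^{\otimes n}}\,f(x)g(y)h(z)\big|\ge\varepsilon,\tag{1}$$
with bounds independent of $n$. Some hypothesis on $\mu$ is needed, as the case $x=y=z$ shows. The standard one is that $\mu$ be *pairwise-connected*, meaning that the support of each two-coordinate marginal is a connected bipartite graph. The survey [13] describes this subject and its origins in constraint satisfaction.

Under a stronger connectivity hypothesis, Mossel [14] showed that (1) forces $f$ to correlate with a function of low degree. Bhangale, Khot and Minzer [6] treated distributions with no embedding into $\mathbb Z$, where characters of finite groups also appear. The general pairwise-connected case is due to Bhangale, Khot, Liu and Minzer [3]. Their results underlie later work on correlations of higher arity [4], on the density Hales–Jewett theorem [5], and on parallel repetition [2].

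Call $P(x)=\prod_iP_i(x_i)$ a *product function* if every $P_i$ has modulus 1. The global theorem [3, Theorem 1] deduces from (1) that $|\langle f,LP\rangle|\ge\delta$ for a product function $P$ and a function $L$ with $\|L\|_2\le1$, where
$$\deg L\le\exp(\varepsilon^{-O(1)}),\qquad \delta=\exp(-\exp(\varepsilon^{-O(1)})).$$
The local theorem [3, Theorem 2] concerns random restrictions of $f$ and has $\delta=\exp(-\varepsilon^{-O(1)})$. The remark following these theorems raises the question of whether both hold with $\delta=\varepsilon^{O(1)}$. In this paper we answer that question affirmatively.

### 1.1. Outline of the method

Our starting point is the scheme of Candela, González-Sánchez and Szegedy [8]. On an abelian group, the diagonals of the matrix $(f\otimes\overline f)(x,x')=f(x)\overline{f(x')}$ are the multiplicative derivatives of $f$. They regularize each diagonal in a way that keeps the matrix self-adjoint, and they recover the structured components of $f$ from its dominant eigenvectors. We use none of their theorems, but we carry this scheme over to product spaces.

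A diagonal of $\Sigma^n\times\Sigma^n$ is specified by a set $J\subset[n]$ and two words $a,a'\in\Sigma^J$ that differ in every coordinate. It consists of the pairs $((a,b),(a',b))$ with $b\in\Sigma^{J^c}$. On this diagonal, $f\otimes\overline f$ equals the derivative $b\mapsto f(a,b)\overline{f(a',b)}$.

We use a linear map $\mathcal K_t$, with $t\in(0,1/2]$, that denoises all these derivatives at once. For the uniform measure on $\Sigma$, it applies to the derivative above the operator
$$t^{|J|}\bigotimes_{i\notin J}\big(t\,\mathrm{id}+(1-t)|\Sigma|\,\mathbb E_{b_i}\big),$$
which is a multiple of the usual noise operator. Definition 2.1 gives the general form.

The matrix $\mathcal K_t(f\otimes\overline f)$ is positive semidefinite, and we show that (1) gives it a large eigenvalue. On a group, shift invariance would now identify the eigenvectors as characters. Here there are no shifts, and the dominant eigenvectors may be far from all product functions. Our substitute is that *a large eigenvalue is still detected by a product vector, once the denoising is made stronger by a constant factor*.

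### 1.2. Main results for bounded functions

Let $\nu$ be a distribution with full support on $\Sigma$, and equip $\Sigma^n$ with $\nu^{\otimes n}$. A function has *degree at most $k$* if it is a sum of functions of at most $k$ coordinates. We write $F=\sum_kF^{=k}$ for the resulting orthogonal decomposition, and set
$$T_\theta F=\sum_k\theta^kF^{=k},\qquad \operatorname{Stab}_\theta(F)=\langle T_\theta F,F\rangle.$$
The notation $A\sim p$ means that $A$ contains each element of $[n]$ independently with probability $p$. We write $P_A=\prod_{i\in A}P_i$. When $\mu$ is given, we discard letters of probability zero and take $\nu$ to be its first marginal.

**Theorem 1.1 (Polynomial inverse theorem).** *For every $\alpha\in(0,1/2]$ there is $C\le\alpha^{-O(1)}$ with the following property. Let $\mu$ have all its nonzero atoms at least $\alpha$, and suppose that the supports of its marginals on $\Sigma\times\Gamma$ and $\Sigma\times\Phi$ are connected. If 1-bounded functions $f,g,h$ satisfy (1) with $\varepsilon\in(0,1/2]$, then there is a product function $P$ with*
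$$\operatorname{Stab}_{1-1/C}(f\overline P)\ge\varepsilon^C.$$
*Moreover:*

1. *There is $L$ of degree at most $C\log(1/\varepsilon)$ with $\|L\|_2\le1$ and $|\langle f,LP\rangle|\ge\varepsilon^C$.*
2. *Suppose that $0<\delta\le1/C$ and $\nu=(1-\delta)\nu'+\delta\nu''$ for distributions $\nu',\nu''$. Then with probability at least $\varepsilon^C$ over $A\sim\delta$ and $b\sim(\nu')^{A^c}$, we have*
$$\big|\mathbb E_{a\sim(\nu'')^A}f(a,b)\overline{P_A(a)}\big|\ge\varepsilon^C.$$

Part 1 is the polynomial form of the global theorem of [3]. Part 2, with $\nu''$ uniform and $\delta=\varepsilon^C$, is the polynomial form of the local theorem. It also allows a constant proportion of the coordinates to remain free.

Call $u:\Sigma\to S^1$ an *embedding function* if there are $u':\Gamma\to S^1$ and $u'':\Phi\to S^1$ with $u(x)u'(y)u''(z)=1$ on the support of $\mu$. The conclusion in [6] is phrased in terms of such functions. We obtain this refinement with polynomial bounds, whether or not $\mu$ embeds into $\mathbb Z$.

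**Theorem 1.2.** *If $\mu$ is pairwise-connected, then in Theorem 1.1 every $P_i$ can be taken to be an embedding function, after increasing $C$ to another constant depending only on $\alpha$.*

The counterpart of the $U^2$-norm introduced in [3] is the *swap norm* $\operatorname{swap}(f)^{1/4}$, where
$$\operatorname{swap}(f)=\mathbb E\,f(x)f(y)\overline{f(x')f(y')}.$$
Here $x,y\sim\nu^{\otimes n}$ are independent, and $(x',y')$ arises from $(x,y)$ by exchanging the coordinates in a uniformly random subset of $[n]$. The inverse theorem for this norm in [3] is local and has exponential losses.

**Theorem 1.3 (Inverse theorem for the swap norm).** *For every $\eta\in(0,1]$ there is $C_\eta$, independent of $\Sigma$, $\nu$ and $n$, with the following property. If $f$ is 1-bounded and $\operatorname{swap}(f)\ge\varepsilon$ with $\varepsilon\in(0,1/2]$, then*
$$|\langle f,LP\rangle|\ge\tfrac12\,\varepsilon^{1/2+\eta}$$
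*for some product function $P$ and some $L$ of degree at most $C_\eta\log(1/\varepsilon)$ with $\|L\|_2\le1$.*

Neither the exponent $1/2$ nor the logarithmic order of the degree can be lowered (Example 5.4).

### 1.3. The underlying spectral theorem

These results follow from a statement about positive operators on a tensor product $H=H_1\otimes\cdots\otimes H_n$ of finite-dimensional complex Hilbert spaces. A *state* is a positive semidefinite operator of trace 1. A *product vector* is a tensor product of unit vectors $P_i\in H_i$. For operators, $\|\cdot\|$ denotes the operator norm.

**Theorem 1.4 (Product vectors detect the top eigenvalue).** *There is an absolute constant $c>0$ with the following property. Let $t\in(0,1/2]$, $\eta\in(0,1]$ and $\gamma=c\eta^7t^5$. For every state $\rho$ on $H$ there is a product vector $P$ such that*
$$\langle\mathcal K_\gamma(\rho)P,P\rangle\ge\|\mathcal K_t(\rho)\|^{1+\eta}.$$

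After the preliminaries of Section 2, the argument has three parts.

**Local structure.** In Section 3 we contract $\rho$ and a top eigenvector of $\mathcal K_t(\rho)$ against the same vector on a random set of coordinates. On a second random set, the dominant eigenvectors of the resulting one-coordinate matrices form a product vector that detects $\rho$.

**From local to global structure.** In Section 4 we assemble these local vectors into a single one, with an arbitrarily small loss in the exponent. This proves Theorem 1.4.

**Return to functions.** In Section 5 we use boundedness to replace product vectors by product functions. In Section 6 we deduce a large eigenvalue from (1).

### 1.4. Connections with earlier work

The overall route, through the swap norm, a local theorem and an agreement argument, is that of [3]. The proof there raises the swap norm by a long iteration of random restrictions, which causes the first exponential loss. Proposition 3.3 replaces this iteration by one inequality.

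For a unit vector $f$, the number $\operatorname{swap}(f)$ is the acceptance probability of the quantum product test. Harrow and Montanaro [12] expressed this probability through partial traces and the depolarizing channel, and Lemma 2.2 is their computation. Their analysis, like that of [17], compares the acceptance probability with the overlap with a single product state. It gives no structure when this probability is below $1/2$.

Conditioning on a random set of coordinates to approach a product distribution is familiar from correlation rounding [16] and from its quantum version [7]. Formula (3) is the usual tool behind quantum de Finetti theorems [9]. We also use the operator geometric mean [1], dependent random choice [11], hypercontractivity [15] and the tensor power trick.

## 2. Basic notions

For $A\subset[n]$ let $H_A=\bigotimes_{i\in A}H_i$. An operator on $H_A$ acts on larger tensor products by tensoring with the identity. For an operator $\rho$ on $H$, let $\rho_A$ be the operator on $H_A$ obtained by tracing out the other factors. We write $X\preceq Y$ if $Y-X$ is positive semidefinite, and $\langle X\rangle_\rho=\operatorname{tr}(\rho X)$.

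We use two standard facts throughout. First, inequalities $0\preceq X_i\preceq Y_i$ can be tensored. Second, a state and a self-adjoint operator define a probability distribution on the spectrum of that operator, to which Jensen's inequality applies.

### 2.1. The denoising operator $\mathcal K_t$

**Definition 2.1.** For an operator $\rho$ on $H$, let $\mathcal K_t(\rho)=\mathbb E_{A\sim t}\,\rho_A$, viewed as an operator on $H$. We write $\mathcal K=\mathcal K_{1/2}$. The same definition applies on any $H_B$, using random subsets of $B$.

On $H\otimes H$, let $F_i$ exchange the two copies of $H_i$. Define the commuting operators
$$\Pi_i=\tfrac12(1+F_i),\qquad \Pi_A=\prod_{i\in A}\Pi_i,\qquad D_A=\sum_{i\in A}(1-\Pi_i),\qquad D=D_{[n]}.$$
Thus $\Pi_i$ projects onto the tensors that are symmetric in coordinate $i$, and $D$ counts the antisymmetric coordinates. We interpret $0^D$ as $\Pi_{[n]}$.

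**Lemma 2.2.** *For positive semidefinite $\sigma,\rho$ we have*
$$\langle\mathcal K_t(\rho)\rangle_\sigma=\big\langle(1-2t)^D\big\rangle_{\sigma\otimes\rho}=\langle\mathcal K_t(\sigma)\rangle_\rho.\tag{2}$$
*In particular $\langle\mathcal K(\rho_A)\rangle_\sigma=\langle\Pi_A\rangle_{\sigma\otimes\rho}$.*

*Proof.* Expanding in a product basis gives $\langle\rho_A\rangle_\sigma=\langle\prod_{i\in A}F_i\rangle_{\sigma\otimes\rho}$. The average of $\prod_{i\in A}F_i$ over $A\sim t$ is $\prod_i(1-t+tF_i)=(1-2t)^D$. ∎

By Schur's lemma, $\Pi_i$ is a positive multiple of the average of $vv^*\otimes vv^*$ over the unit sphere of $H_i$. Hence, for each $S\subset[n]$, there is a finite positive measure $\omega_S$ on the product vectors of $H_S$ such that
$$\Pi_S=\int vv^*\otimes vv^*\,d\omega_S(v).\tag{3}$$

### 2.2. Product vectors

For a unit vector $a$ let $Q_a=1-aa^*$. For a product vector $P$ let $N_P=\sum_iQ_{P_i}$, a sum of commuting projections. Then
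$$\mathcal K_\gamma(PP^*)=\prod_i(1-\gamma Q_{P_i})=(1-\gamma)^{N_P}.$$
By (2), the quantity to be bounded below in Theorem 1.4 is therefore
$$m_\gamma(\rho):=\max_P\langle\mathcal K_\gamma(\rho)P,P\rangle=\max_P\big\langle(1-\gamma)^{N_P}\big\rangle_\rho.$$
We compare unit vectors using the pseudometric
$$\mathrm d(a,b)=\|Q_a-Q_b\|=(1-|\langle a,b\rangle|^2)^{1/2}.$$

**Lemma 2.3.** *Let $a,b$ be unit vectors and let $\mathrm d=\mathrm d(a,b)$.*

1. *If $0\le4s\le t\le1$, then $1-sQ_b\succeq e^{-4s\mathrm d^2}(1-tQ_a)$.*
2. *We have $\|(1-\tfrac14Q_a)(1-\tfrac14Q_b)\|\le e^{-\mathrm d^2/32}$.*

*Proof.* Since $\|Q_bv\|\le\|Q_av\|+\mathrm d\|v\|$, we have $Q_b\preceq2Q_a+2\mathrm d^2$. As $1-2s\mathrm d^2\ge1/2$ and $t\ge4s$, this gives
$$1-sQ_b\succeq(1-2s\mathrm d^2)(1-tQ_a).$$
Part 1 follows because $1-x\ge e^{-2x}$ on $[0,1/2]$.

For part 2 we may assume that $\mathrm d>0$. Call the two factors $X$ and $Y$. Then
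$$\|XY\|^2\le\|X^{1/2}Y^{1/2}\|^2=\|X^{1/2}YX^{1/2}\|.$$
On the plane spanned by $a$ and $b$, the last operator has trace $(25-\mathrm d^2)/16$, and both its eigenvalues are at least $9/16$. On the orthogonal complement it equals $9/16$. Its norm is thus at most $1-\mathrm d^2/16$. ∎

## 3. Local product structure from a dominant eigenvector

In this section we show that a large eigenvalue of $\mathcal K_t(\rho)$ makes $m_{1/4}(\rho_A)$ large on average over a sparse random set $A$.

### 3.1. Pairs of states with few antisymmetric coordinates

The first lemma is the source of all the product vectors in this paper.

**Lemma 3.1.** *Let $\sigma,\tau$ be states on $H_A$. For $i\in A$, let $P_i$ be a unit eigenvector of $\tau_{\{i\}}$ for its largest eigenvalue. Then*
$$\mathcal K(\sigma)\preceq\big\langle64^{D_A}\big\rangle_{\sigma\otimes\tau}\;(3/4)^{N_P}.$$

*Proof.* Fix $i$ and put $Q=Q_{P_i}$. We claim that on $H_i\otimes H_i$,
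$$\Pi_i\preceq(3/2)^Q\otimes(3/4)^Q,\qquad (3/2)^Q\otimes(1/4)^Q\preceq4^{1-\Pi_i}.\tag{4}$$
Split this space into the line through $P_i\otimes P_i$, the space $P_i^\perp\otimes P_i^\perp$, and the planes with basis $(e\otimes P_i,\,P_i\otimes e)$, where $e$ runs over an orthonormal basis of $P_i^\perp$. All four operators preserve these pieces.

On the line they all equal 1. On $P_i^\perp\otimes P_i^\perp$ the two tensor products equal $9/8$ and $3/8$, while $\Pi_i\preceq1\preceq4^{1-\Pi_i}$. On each plane, the differences between the right and left sides in (4) are
$$\begin{pmatrix}1&-1/2\\-1/2&1/4\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&-3/2\\-3/2&9/4\end{pmatrix}.$$
Both are positive semidefinite, which proves the claim.

Now tensor (4) over $i\in A$. Put $U=\langle(3/2)^{N_P}\rangle_\sigma$ and $V=\langle4^{D_A}\rangle_{\sigma\otimes\tau}$. By Lemma 2.2, the first inequality gives $\langle\mathcal K(\sigma)\rangle_\xi\le U\langle(3/4)^{N_P}\rangle_\xi$ for every state $\xi$. That is,
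$$\mathcal K(\sigma)\preceq U\,(3/4)^{N_P}.$$
The second inequality gives $U\langle4^{-N_P}\rangle_\tau\le V$. By the choice of $P$,
$$\langle N_P\rangle_\tau=\sum_{i\in A}\big(1-\|\tau_{\{i\}}\|\big)\le\sum_{i\in A}\big(1-\operatorname{tr}(\sigma_{\{i\}}\tau_{\{i\}})\big)=2\langle D_A\rangle_{\sigma\otimes\tau}.$$
Two applications of Jensen's inequality then give $\langle4^{-N_P}\rangle_\tau\ge V^{-2}$. Hence $U\le V^3\le\langle64^{D_A}\rangle_{\sigma\otimes\tau}$. ∎

### 3.2. An inequality for two disjoint sets of coordinates

We need a special case of the monotonicity of the operator geometric mean [1].

**Lemma 3.2.** *If $0\preceq G\preceq X$, $G\preceq Y$ and $XY=YX$, then $\langle G\rangle_\sigma^2\le\langle XY\rangle_\sigma$ for every state $\sigma$.*

*Proof.* By adding a small multiple of the identity, we may assume that $X$ and $Y$ are invertible. The operators $X^{-1/2}G^{1/2}$ and $G^{1/2}Y^{-1/2}$ are contractions, so $X^{-1/2}GY^{-1/2}$ has spectral radius at most 1. Conjugating it by $X^{1/4}Y^{-1/4}$ gives the positive semidefinite operator $(XY)^{-1/4}G(XY)^{-1/4}$. Hence $G\preceq(XY)^{1/2}$, and Jensen's inequality finishes the proof. ∎

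**Proposition 3.3.** *For states $\sigma,\rho$ on $H$ and disjoint sets $S,A\subset[n]$, we have*
$$\langle\Pi_{S\cup A}\rangle_{\sigma\otimes\rho}^2\le\big\langle\Pi_S\,64^{D_A}\big\rangle_{\sigma\otimes\rho}\;m_{1/4}(\rho_A).$$

*Proof.* Let $G=\mathcal K(\rho_{S\cup A})$, $X=\mathcal K(\rho_S)$ and $Y=\mathcal K(\rho_A)$. The projection $\Pi_{S\cup A}$ lies below both $\Pi_S$ and $\Pi_A$, so Lemma 2.2 gives $0\preceq G\preceq X$ and $G\preceq Y$. The operators $X$ and $Y$ act on different factors, so they commute. By Lemma 3.2, the left side of the proposition is at most $\langle XY\rangle_\sigma$.

For a unit vector $v\in H_S$, define the positive semidefinite operator
$$\sigma^v=(v^*\otimes1)\,\sigma_{S\cup A}\,(v\otimes1)$$
on $H_A$, and define $\rho^v$ in the same way. By (3) we have $X=\int\operatorname{tr}(\rho^v)\,vv^*\,d\omega_S(v)$. Using the symmetry in (2), we obtain
$$\langle XY\rangle_\sigma=\int\operatorname{tr}(\rho^v)\,\langle\mathcal K(\rho_A)\rangle_{\sigma^v}\,d\omega_S(v)=\int\operatorname{tr}(\rho^v)\,\langle\mathcal K(\sigma^v)\rangle_{\rho_A}\,d\omega_S(v).$$
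Apply Lemma 3.1 to the normalizations of $\sigma^v$ and $\rho^v$. It bounds the last integrand by
$$\big\langle64^{D_A}\big\rangle_{\sigma^v\otimes\rho^v}\;m_{1/4}(\rho_A).$$
This bound also holds when $\sigma^v$ or $\rho^v$ is zero. By (3), the integral of its first factor is $\langle\Pi_S64^{D_A}\rangle_{\sigma\otimes\rho}$. ∎

The factor $64^{D_A}$ becomes harmless when $A$ is much sparser than $S$.

**Proposition 3.4.** *Let $t\in(0,1/2]$, $\eta\in(0,1]$ and $p=\eta t/128$. Every state $\rho$ satisfies*
$$\mathbb E_{A\sim p}\,m_{1/4}(\rho_A)\ge\|\mathcal K_t(\rho)\|^{1+\eta}.$$

*Proof.* Let $\sigma$ be the projection onto a top eigenvector of $\mathcal K_t(\rho)$. Put $Z(x)=\langle x^D\rangle_{\sigma\otimes\rho}$ and $\theta=1-t$. By (2), we have $Z(\theta)\ge Z(1-2t)=\|\mathcal K_t(\rho)\|$.

Place each coordinate independently in $A$ with probability $p$, in $S$ with probability $t-p$, and in neither set with probability $\theta$. Computing one coordinate at a time, we find
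$$\mathbb E\,\Pi_{S\cup A}=\theta^D,\qquad \mathbb E\,\Pi_S64^{D_A}=(\theta+64p)^D.$$
Proposition 3.3 and the Cauchy–Schwarz inequality give
$$Z(\theta)^2\le Z(\theta+64p)\;\mathbb E_A\,m_{1/4}(\rho_A).$$
Since $\theta\ge1/2$, we have $\theta^{1-\eta}\ge\theta(1+\eta t)\ge\theta+64p$. Jensen's inequality therefore gives
$$Z(\theta+64p)\le Z(\theta^{1-\eta})\le Z(\theta)^{1-\eta}.$$
Hence $\mathbb E_A\,m_{1/4}(\rho_A)\ge Z(\theta)^{1+\eta}$. ∎

## 4. A structure theorem for $\mathcal K_t(\rho)$ in terms of product vectors

The product vector supplied by Proposition 3.4 depends on $A$. We now remove this dependence.

### 4.1. Assembling the local vectors

**Proposition 4.1.** *Let $p,\eta\in(0,1]$, $s=\eta p^2/10^4$ and $\gamma=s^2p$. Every state $\rho$ satisfies*
$$m_\gamma(\rho)\ge\tfrac16\big(\mathbb E_{A\sim p}\,m_{1/4}(\rho_A)\big)^{1+\eta}.$$

*Proof.* Put $\delta=\mathbb E_A\,m_{1/4}(\rho_A)$ and $\ell=\log(8/\delta^2)\ge2$. For each $A$, fix a product vector $P^A\in H_A$ attaining $m_{1/4}(\rho_A)$. Define
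$$R_A=(3/4)^{N_{P^A}},\qquad \Delta(A,A')=\sum_{i\in A\cap A'}\mathrm d(P_i^A,P_i^{A'})^2.$$
Random sets below are independent and have density $p$. For $w_i\in[0,1]$, the inequality $1-e^{-w_i}\ge w_i/2$ gives
$$\mathbb E_A\exp\Big(-\sum_{i\in A}w_i\Big)\le\exp\Big(-\frac p2\sum_iw_i\Big).\tag{5}$$

*Step 1: many pairs of local vectors agree.* Let $\mathcal G=\{A:\langle R_A\rangle_\rho\ge\delta/2\}$ and $R=\mathbb E_A1_{\mathcal G}(A)R_A$. Then $\|R\|\ge\langle R\rangle_\rho\ge\delta/2$. By part 2 of Lemma 2.3,
$$2e^{-\ell}=\delta^2/4\le\|R^2\|\le\mathbb E_{A,A_0}1_{\mathcal G}(A)\,e^{-\Delta(A,A_0)/32}.$$
The families $\mathcal F(A_0)=\{A\in\mathcal G:\Delta(A,A_0)\le32\ell\}$ therefore satisfy $\mathbb E_{A_0}\mathbb P(\mathcal F(A_0))\ge e^{-\ell}$.

*Step 2: one family agrees with itself.* If $A,A'\in\mathcal F(A_0)$, then the triangle inequality gives
$$\sum_{i\in A_0\cap A\cap A'}\mathrm d(P_i^A,P_i^{A'})^2\le128\ell.$$
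For fixed $A,A'$, by (5) and Markov's inequality, this has probability at most $e^{128\ell-p\Delta(A,A')/2}$ over $A_0$. Hence
$$Y(A_0):=\mathbb E_{A,A'}\,1[A,A'\in\mathcal F(A_0)]\,e^{p\Delta(A,A')/2}$$
has mean at most $e^{128\ell}$. We can thus fix $A_0$ such that $\mathcal F=\mathcal F(A_0)$ satisfies
$$\mathbb P(\mathcal F)^2-e^{-131\ell}Y(A_0)\ge e^{-2\ell}-e^{-3\ell}\ge e^{-4\ell}.$$
Write $\mathbb E_{\mathcal F}$ for expectation with all random sets conditioned to lie in $\mathcal F$. The last display and Jensen's inequality give
$$\mathbb P(\mathcal F)\ge e^{-2\ell},\qquad \mathbb E_{\mathcal F}\,\Delta(A,A')\le262\ell/p.\tag{6}$$

*Step 3: the global vector.* Let $\pi_i=\mathbb E_{\mathcal F}1[i\in A]$ and $J=\{i:\pi_i<p/4\}$. By Jensen's inequality, (5) and (6),
$$e^{-p|J|/4}\le\mathbb E_{\mathcal F}\,e^{-|A\cap J|}\le e^{2\ell-p|J|/2}.$$
So $\sum_{i\in J}\pi_i\le p|J|/4\le2\ell$.

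For $i\in J$, let $P_i$ be any unit vector. For $i\notin J$, averaging over the sets $A'\in\mathcal F$ containing $i$ gives a vector $P_i$, among the $P_i^{A'}$, such that
$$\mathbb E_{\mathcal F}\,1[i\in A]\,\mathrm d(P_i^A,P_i)^2\le\pi_i^{-1}\,\mathbb E_{\mathcal F}\,1[i\in A\cap A']\,\mathrm d(P_i^A,P_i^{A'})^2.$$
Put $E(A)=\sum_{i\in A}\mathrm d(P_i^A,P_i)^2$. Summing over $i$ gives
$$\mathbb E_{\mathcal F}E(A)\le2\ell+\frac4p\cdot\frac{262\ell}p\le\frac{1050\ell}{p^2}.$$

*Step 4: the global vector detects $\rho$.* Let $W=\mathbb E_{\mathcal F}\prod_{i\in A}(1-sQ_{P_i})$. Part 1 of Lemma 2.3 gives $\prod_{i\in A}(1-sQ_{P_i})\succeq e^{-4sE(A)}R_A$. Since $\mathcal F\subset\mathcal G$, Jensen's inequality yields
$$\langle W\rangle_\rho\ge\tfrac\delta2\,e^{-4200s\ell/p^2}.$$
Consider a joint eigenspace of the projections $Q_{P_i}$ on which $N_P=k$. There $W$ is a scalar, and by (6) this scalar is at most
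$$\min\{1,\;e^{2\ell}(1-sp)^k\}\le\big(e^{2\ell}(1-sp)^k\big)^s\le e^{2s\ell}(1-\gamma)^k.$$
Thus $W\preceq e^{2s\ell}(1-\gamma)^{N_P}$. As $4202s/p^2\le\eta/2$, we conclude that
$$m_\gamma(\rho)\ge\tfrac\delta2\,e^{-\eta\ell/2}\ge\delta^{1+\eta}/6.\qquad∎$$

### 4.2. The spectral theorem and its dual form

*Proof of Theorem 1.4.* Apply Propositions 3.4 and 4.1 with $\eta/3$ in place of $\eta$. The resulting $\gamma$ equals $c\eta^7t^5$ for an absolute constant $c$. Since $(1+\eta/3)^2\le1+\eta$ and $\|\mathcal K_t(\rho)\|\le1$, every state satisfies
$$m_\gamma(\rho)\ge\tfrac16\|\mathcal K_t(\rho)\|^{1+\eta}.$$
Apply this to $\rho^{\otimes r}$, viewed as a state with $rn$ tensor factors. We have $\mathcal K_t(\rho^{\otimes r})=\mathcal K_t(\rho)^{\otimes r}$ and $m_\gamma(\rho^{\otimes r})=m_\gamma(\rho)^r$. Taking $r$-th roots and letting $r\to\infty$ removes the factor $1/6$. ∎

By duality, the whole denoised matrix is controlled by denoised product vectors.

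**Corollary 4.2.** *Let $t,\eta,\gamma$ be as in Theorem 1.4. For every state $\rho$ and every $\tau>0$, there is a probability measure $\kappa$ on product vectors such that*
$$\mathcal K_t(\rho)\preceq\tau+\tau^{-\eta}\int\mathcal K_\gamma(PP^*)\,d\kappa(P).$$

*Proof.* Let $\sigma$ be a state and put $x=\langle\mathcal K_t(\rho)\rangle_\sigma$. By (2) we have $x\le\|\mathcal K_t(\sigma)\|$. Theorem 1.4 gives
$$x\le\tau+\tau^{-\eta}x^{1+\eta}\le\tau+\tau^{-\eta}\max_P\langle\mathcal K_\gamma(PP^*)\rangle_\sigma.$$
Now apply the minimax theorem to the set of states and the convex hull of the operators $\mathcal K_\gamma(PP^*)$. Both sets are compact and convex. ∎

## 5. Consequences for bounded functions

From now on $H_i=L^2(\Sigma,\nu)$, and $f\otimes\overline f$ acts as the operator $ff^*$. Its partial trace on $H_A$ is $\mathbb E_b\,f_bf_b^*$, where $f_b=f(\cdot,b)$ for $b\in\Sigma^{A^c}$. For functions $u_1,\dots,u_n$ on $\Sigma$, put
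$$W_\gamma(f,u)=\mathbb E_{A\sim\gamma}\,\mathbb E_b\,|\langle f_b,u_A\rangle|^2.$$
If $u$ is a product vector, this equals $\langle(1-\gamma)^{N_u}f,f\rangle$. If $u$ is a product function, it also equals $\operatorname{Stab}_{1-\gamma}(f\overline u)$.

Boundedness forces a detecting vector to be close to a product function.

**Lemma 5.1.** *Suppose that $f$ is 1-bounded, that $\|u_i\|_2\le1$ for all $i$, and that $W_\gamma(f,u)\ge w>0$. Then*
$$\sum_i(1-\|u_i\|_1^2)\le\gamma^{-1}\log(1/w).$$

*Proof.* We have $|\langle f_b,u_A\rangle|\le\prod_{i\in A}\|u_i\|_1$. Hence $w\le\prod_i\big(1-\gamma(1-\|u_i\|_1^2)\big)$. ∎

**Proposition 5.2.** *There is an absolute constant $c'>0$ with the following property. Let $t\in(0,1/2]$, $\eta\in(0,1]$ and $\gamma'=c'\eta^8t^5$. Suppose that $f$ is 1-bounded and $\|\mathcal K_t(f\otimes\overline f)\|^{1+\eta}\ge w>0$. Then some product function $P$ satisfies $\operatorname{Stab}_{1-\gamma'}(f\overline P)\ge w$. Moreover $|\langle f,LP\rangle|\ge(w/2)^{1/2}$ for some $L$ of degree at most $\log(2/w)/\gamma'$ with $\|L\|_2=1$.*

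*Proof.* Put $\lambda=\|\mathcal K_t(f\otimes\overline f)\|\le1$ and $\eta_0=\eta/3$. Apply Theorem 1.4, with parameter $\eta_0$, to the state $ff^*/\|f\|_2^2$. Since $\|f\|_2\le1$, we obtain a product vector $u$ with
$$W_\gamma(f,u)\ge w_0:=\lambda^{1+\eta_0}.$$
Let $P_i=u_i/|u_i|$, with the value 1 where $u_i$ vanishes. Then $\mathrm d(u_i,P_i)^2=1-\|u_i\|_1^2$. Put $\gamma'=\eta_0\gamma/4$. Part 1 of Lemma 2.3 and Lemma 5.1 give
$$W_{\gamma'}(f,P)\ge\exp\Big(-4\gamma'\sum_i\mathrm d(u_i,P_i)^2\Big)W_\gamma(f,u)\ge w_0^{1+\eta_0}\ge\lambda^{1+\eta}\ge w.$$
Degrees above $k=\log(2/w)/\gamma'$ contribute at most $w/2$ to $\operatorname{Stab}_{1-\gamma'}(f\overline P)$. So we can take $L$ to be the normalized projection of $f\overline P$ onto the functions of degree at most $k$. ∎

*Proof of Theorem 1.3.* Let $\rho=ff^*$. By Lemma 2.2,
$$\operatorname{swap}(f)=\langle\Pi_{[n]}\rangle_{\rho\otimes\rho}=\langle\mathcal K(\rho)f,f\rangle\le\|\mathcal K(\rho)\|.$$
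Apply Proposition 5.2 with $t=1/2$ and $w=\varepsilon^{1+\eta}$. ∎

The *diamond test* of Dinur and Golubev [10] accepts $F:\Sigma^n\to\mathbb F_q$, for $q$ prime, if $F(x)+F(y)=F(x')+F(y')$, with the four points drawn as in the swap norm. Its low-soundness analysis in [3, §1.2] has the same doubly exponential loss as the global theorem.

**Corollary 5.3.** *Suppose that $F$ passes the diamond test with probability at least $1/q+\varepsilon$, where $\varepsilon\in(0,1/2]$. Then for some $j\ne0$, the function $e^{2\pi ijF/q}$ satisfies the conclusion of Theorem 1.3. The bounds depend on neither $q$ nor $\Sigma$.*

*Proof.* The acceptance probability is $q^{-1}\sum_{j\in\mathbb F_q}\operatorname{swap}(e^{2\pi ijF/q})$, and the term $j=0$ contributes $1/q$. ∎

**Example 5.4.** We check that Theorem 1.3 is sharp in both respects, with $\Sigma=\{\pm1\}$ and $\nu$ uniform.

For the exponent, let $f$ be a bent function of $2m$ parities taken on disjoint blocks of length $N$. Then $f$ is a combination of $K=4^m$ characters $\chi$, with coefficients $\pm K^{-1/2}$. The vectors $\chi\otimes\chi$ are orthonormal and are fixed by $\Pi_{[n]}$, so $\operatorname{swap}(f)\ge1/K$.

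Any two of these characters have orthogonal factors in at least $N$ coordinates. Given $P$, all but at most one of them therefore satisfy $\sum_i\mathrm d(\chi_i,P_i)^2\ge N/4$. For those characters, and for $L$ of degree at most $k$ with $\|L\|_2\le1$, we have
$$|\langle\chi,LP\rangle|^2\le2^k\operatorname{Stab}_{1/2}(\chi\overline P)\le2^ke^{-N/8}.$$
Thus $|\langle f,LP\rangle|\le K^{-1/2}+o(1)$ as $N\to\infty$, for every fixed $k$.

For the degree, we use the functions $f_0$ from [3, §1.3], which are signs of random quadratic forms. They satisfy $\operatorname{swap}(f_0)\ge c_0>0$ and have correlation $o(1)$ with every product function. The tensor power $f=f_0^{\otimes m}$ has $\operatorname{swap}(f)\ge c_0^m$. For every $P$, the function $f\overline P$ is a tensor product of $m$ bounded functions of mean $o(1)$. Its weight below degree $m$ is therefore $o(1)$.

## 6. Consequences for three-wise correlations

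### 6.1. From a correlation to a large eigenvalue

We use the General Hypercontractivity Theorem [15, Chapter 10] in the following form. If all atoms of $\nu$ are at least $\alpha$, if $\beta\in(0,1)$, and if $0\le\theta\le\alpha^\beta\frac{1-\beta}{1+\beta}$, then every function $\phi$ on a power of $(\Sigma,\nu)$ satisfies
$$\langle T_\theta\phi,\phi\rangle\le\|\phi\|_{2/(1+\beta)}^2\le\|\phi\|_1^{2\beta}\,\|\phi\|_2^{2(1-\beta)}.\tag{7}$$
The second inequality is Hölder's.

**Proposition 6.1.** *Under the hypotheses of Theorem 1.1, put $t=\alpha^3/4$ and $\beta=t/(2+\log(1/\alpha))$. Then*
$$\|\mathcal K_t(f\otimes\overline f)\|\ge\varepsilon^{4/\beta}.$$

*Proof.* We identify a symmetric coupling of $\nu$ with itself with the corresponding self-adjoint Markov operator on $L^2(\nu)$. For two such couplings $M_1,M_2$, define
$$\Box(M_1,M_2)=\mathbb E\,f(a,c)\,\overline{f(a',c)}\,\overline{f(a,c')}\,f(a',c').$$
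Here $B_1\sqcup B_2$ is a uniformly random partition of $[n]$, and $(a,a')\sim M_1^{\otimes B_1}$ and $(c,c')\sim M_2^{\otimes B_2}$ are independent. For fixed $B_1,c,c'$, this expression is the quadratic form of $M_1^{\otimes B_1}$ at the function $a\mapsto f(a,c)\overline{f(a,c')}$. The analogous statement holds for $M_2$. So $\Box$ is nondecreasing in each argument on positive semidefinite couplings.

*Step 1: removing $g$ and $h$.* In (1), condition on $y_{B_1}$ and $z_{B_2}$. The variables $(x,z)_{B_1}$ and $(x,y)_{B_2}$ are then independent. The function $h$ depends only on the first, and $g$ only on the second. Two applications of the Cauchy–Schwarz inequality, followed by Jensen's inequality, give
$$\varepsilon^4\le\Box(M_y,M_z).$$
Here $M_y$ couples two copies of $x$ that are conditionally independent given $y$, and $M_z$ is defined likewise. Both are positive semidefinite.

*Step 2: passing to noise operators.* The support of $M_y$ is a connected graph on at most $1/\alpha$ letters, and each of its atoms is at least $\alpha^2$. Let $u$ have mean 0 and norm 1. Then $|u(x)-u(x')|^2\ge2$ for some letters $x,x'$. Cauchy–Schwarz along a path between them gives
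$$\langle(1-M_y)u,u\rangle=\tfrac12\,\mathbb E_{M_y}|u(x)-u(x')|^2\ge2\alpha^3.$$
The same holds for $M_z$. Hence $M_y\preceq T_{1-4t}$ and $M_z\preceq T_{1-2t}$, so
$$\varepsilon^4\le\Box(T_{1-4t},T_{1-2t}).$$

*Step 3: rewriting with nonnegative functions.* In the last average, each coordinate is resampled between $a$ and $a'$ with probability $2t$. It is resampled between $c$ and $c'$ with probability $t$. Otherwise it is common to all four points.

Let $A'$ be the set of coordinates of the second kind. Form $A$ by adding to $A'$ each coordinate of the first kind with probability $1/2$. Then $A\sim2t$, and given $A$, the set $A'$ is a uniformly random subset of it. Outside $A$, the two points involving $a$ share a word $b$, and the two involving $a'$ share a word $b'$. The pair $(b,b')$ has the law given by $T_\theta$, where $\theta=1-t/(1-2t)$.

Put $\rho^b=f_bf_b^*$. Given $A,A',b,b'$, the average over the remaining variables is $\operatorname{tr}(\rho^b_{A'}\rho^{b'}_{A'})$. By Lemma 2.2 and (3), averaging over $A'$ gives
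$$\langle\Pi_A\rangle_{\rho^b\otimes\rho^{b'}}=\int\phi_v(b)\,\phi_v(b')\,d\omega_A(v),\qquad \phi_v(b)=|\langle f_b,v\rangle|^2.$$

*Step 4: making $b$ and $b'$ independent.* We have
$$\alpha^\beta\,\frac{1-\beta}{1+\beta}\ge\big(1-\beta\log(1/\alpha)\big)(1-2\beta)\ge1-t\ge\theta.$$
So (7) applies to each $\phi_v$. Hölder's inequality in $(A,v)$ then gives
$$\varepsilon^4\le\Big(\mathbb E_A\int\|\phi_v\|_1^2\,d\omega_A\Big)^\beta\Big(\mathbb E_A\int\|\phi_v\|_2^2\,d\omega_A\Big)^{1-\beta}.$$
The second bracket is $\mathbb E_{A,b}\operatorname{swap}(f_b)\le1$. For the first, put $\rho=ff^*$. Since $\phi_v\ge0$, we have $\|\phi_v\|_1=\langle\rho_Av,v\rangle$. By (3) and (2), the first bracket therefore equals
$$\mathbb E_{A\sim2t}\langle\Pi_A\rangle_{\rho\otimes\rho}=\big\langle(1-2t)^D\big\rangle_{\rho\otimes\rho}=\langle\mathcal K_t(\rho)f,f\rangle\le\|\mathcal K_t(\rho)\|.\qquad∎$$

### 6.2. The global and local inverse theorems

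*Proof of Theorem 1.1.* Combine Proposition 6.1 with Proposition 5.2, taking $\eta=1$ and $w=\varepsilon^{8/\beta}$. Both $1/\beta$ and $1/\gamma'$ are at most $\alpha^{-O(1)}$. As $\varepsilon\le1/2$, this gives the stability bound and part 1 for a suitable $C\le\alpha^{-O(1)}$.

For part 2, consider the coupling that draws two equal letters from $\nu'$ with probability $1-\delta$, and otherwise draws two independent letters from $\nu''$. Its operator $M$ is self-adjoint and fixes the constants. Since $(1-\delta)\nu'\ge(1-\delta/\alpha)\nu$, we have
$$\langle Mu,u\rangle=(1-\delta)\,\mathbb E_{\nu'}|u|^2+\delta\,|\mathbb E_{\nu''}u|^2\ge(1-\delta/\alpha)\|u\|_2^2.$$
Thus $M\succeq T_{1-\gamma'}$ whenever $\delta\le\alpha\gamma'$. In that case
$$\mathbb E_{A,b}\big|\mathbb E_{a\sim(\nu'')^A}f(a,b)\overline{P_A(a)}\big|^2=\langle M^{\otimes n}(f\overline P),f\overline P\rangle\ge w.$$
The squared modulus is at most 1, so it is at least $w/2$ with probability at least $w/2$. Enlarging $C$ completes the proof. ∎

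**Remark 6.2.** No connectivity between $y$ and $z$ was used. Theorem 1.1 therefore applies to correlations of any arity, provided that the other variables can be split into two groups, each of which has connected joint support with $x$. We do not treat distributions that lack such a splitting.

### 6.3. Obtaining embedding functions

*Proof of Theorem 1.2.* Let $C$ be the constant from Theorem 1.1 and put $T=T_{1-1/C}$. We first replace $g$ and $h$ by structured functions.

The function $\tilde g(y)=\overline{\mathbb E[f(x)h(z)\mid y]}$ is 1-bounded, and $\mathbb E f\tilde gh=\|\tilde g\|_2^2\ge\varepsilon^2$. Apply Theorem 1.1 in the second variable. It gives a product function $P'$ such that $g_1=\tilde g\,\overline{P'}$ satisfies
$$\mathbb E\big[f\cdot P'\,Tg_1\cdot h\big]=\langle Tg_1,g_1\rangle\ge\varepsilon^{2C}.$$
Since $P'\,Tg_1$ is 1-bounded, we can repeat this in the third variable. We obtain a product function $P''$ and a 1-bounded function $h_1$ with
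$$\big|\mathbb E\,f(x)P'(y)P''(z)\,Tg_1(y)\,Th_1(z)\big|\ge\varepsilon^{4C^2}.\tag{8}$$

Let $\Omega$ be the support of $\mu$, and let $T^\mu_\theta$ be the noise operator on powers of $(\Omega,\mu)$. The function $Tg_1(y)Th_1(z)$ equals $\Lambda^{\otimes n}(g_1\otimes h_1)$, where $\Lambda$ is a Markov kernel from $\Omega$ to $\Gamma\times\Phi$ whose entries are all at least $\xi=(\alpha/C)^2$. Hence
$$\Lambda'(\omega,\cdot)=\frac{\Lambda(\omega,\cdot)-\xi\,\mu\Lambda}{1-\xi}$$
is also a Markov kernel, and $\Lambda=T^\mu_{1-\xi}\Lambda'$. So $Tg_1\,Th_1$ is the image under $T^\mu_{1-\xi}$ of a 1-bounded function.

Put $u_i(x)=\overline{\mathbb E[P_i'(y)P_i''(z)\mid x]}$. By (8) and Cauchy–Schwarz,
$$w:=\varepsilon^{8C^2}\le\|T^\mu_{1-\xi}(fP'P'')\|_2^2\le\big\langle T^\mu_{1-\xi}(fP'P''),fP'P''\big\rangle=W_\xi(f,u).$$
Set $e_i=1-\|u_i\|_1^2$. Lemma 5.1 gives $\sum_ie_i\le\xi^{-1}\log(1/w)$.

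Let $V_i=u_i/|u_i|$, with the value 1 where $u_i$ vanishes. Then $\mathbb E_\mu V_iP_i'P_i''=\|u_i\|_1$, so
$$\mathbb E_\mu|V_iP_i'P_i''-1|^2\le2e_i.$$
The map $(u,u',u'')\mapsto u(x)u'(y)u''(z)$ is a homomorphism from the torus $(S^1)^{\Sigma\sqcup\Gamma\sqcup\Phi}$ to the torus $(S^1)^\Omega$. It embeds the quotient by its kernel as a closed Lie subgroup. The distance of a point from the kernel is therefore at most a constant times the distance of its image from 1. Up to relabelling, only finitely many supports $\Omega$ are possible for a given $\alpha$, so this constant is $O_\alpha(1)$. Thus there are embedding functions $P_i$ with $\mathrm d(V_i,P_i)^2=O_\alpha(e_i)$.

Finally, let $\hat u_i=u_i/\|u_i\|_2$, or $\hat u_i=V_i$ if $u_i=0$. Since $\|u_i\|_2\le1$, we have $W_\xi(f,\hat u)\ge w$ and $\mathrm d(\hat u_i,V_i)^2\le e_i$. Part 1 of Lemma 2.3 now gives
$$\operatorname{Stab}_{1-\xi/4}(f\overline P)\ge w\exp\Big(-\xi\sum_i\mathrm d(\hat u_i,P_i)^2\Big)\ge\varepsilon^{O_\alpha(1)}.$$
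Parts 1 and 2 follow from this bound as in Proposition 5.2 and Subsection 6.2. ∎
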